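\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{setting}[theorem]{Setting}
\numberwithin{equation}{section}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\Av}{Av}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
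\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}

\title[Wild automorphisms in Fujiki's class]{Wild automorphisms of compact complex spaces in Fujiki's class $\mathcal C$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a compact complex space in Fujiki's class $\mathcal C$, of any dimension, which has an automorphism without proper invariant analytic subsets is a complex torus, and that the automorphism has zero entropy. This settles the two K\"ahler conjectures of Jia--Wang and answers their question on class $\mathcal C$. The recent abundance theorem for compact K\"ahler manifolds is used at one step. We also obtain a criterion for an automorphism of positive entropy to have a periodic point, which applies to all Calabi--Yau manifolds in the strict sense.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a compact complex space, always assumed reduced and irreducible. Following Reichstein--Rogalski--Zhang \cite{RRZ}, we call $\sigma\in\Aut(X)$ \emph{wild} if $\emptyset$ and $X$ are the only $\sigma$-invariant analytic subsets. They conjectured that a projective variety with a wild automorphism is abelian, and proved this in dimension at most two. After work of Kirson \cite{Ki}, Oguiso--Zhang \cite{OZ} proved it for threefolds other than Calabi--Yau threefolds, and conjectured that wild automorphisms have zero entropy. Bell--Moosa \cite{BM} proved the first conjecture for automorphisms that are compound fundamental isotrivial.

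Jia--Wang extended both conjectures to compact K\"ahler spaces \cite[Conjectures 1.1 and 1.2]{JW}. They proved the first for threefolds, again apart from the Calabi--Yau case, and the second for threefolds and for some fourfolds \cite[Theorems 1.7 and 1.9]{JW}. They also asked whether the first holds in \emph{Fujiki's class $\mathcal C$}, the class of spaces bimeromorphic to compact K\"ahler manifolds \cite[Question 1.6 (1)]{JW}. We prove all three statements in every dimension.

\begin{theorem}\label{thm:main}
Let $X$ be a compact complex space in Fujiki's class $\mathcal C$ with a wild automorphism $\sigma$. Then $X$ is a complex torus, and $\sigma$ has zero entropy.
\end{theorem}

The hypothesis on $X$ cannot be dropped, because some Inoue surfaces have wild automorphisms \cite[Theorem 1.3]{JW}. Wild automorphisms of tori are described in \cite[Theorem 2.4]{JW}, so the pairs $(X,\sigma)$ in class $\mathcal C$ are now classified. For arbitrary automorphisms we deduce the following.

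\begin{corollary}\label{cor:torus}
Every automorphism of a compact complex space in Fujiki's class $\mathcal C$ has a periodic subvariety which is a complex torus, possibly a point.
\end{corollary}

One step of the proof is of independent interest. It develops the use of Lefschetz formulas in \cite[Section 6]{OZ}.

\begin{theorem}\label{thm:periodic}
Let $X$ be a compact K\"ahler manifold with $H^r(X,\OO_X)=0$ for every odd $r<\dim X$. Then every automorphism of $X$ of positive entropy has a periodic point.
\end{theorem}

We use the following results from recent preprints. They enter only once, in the final proof of Theorem~\ref{thm:main}, to show that $\kappa(X)\ge0$ when $X$ is not uniruled. None of the intermediate results depends on them.

\begin{theorem}\label{thm:input}
Let $X$ be a compact K\"ahler manifold.
\begin{enumerate}
\item If $X$ is not uniruled, then $K_X$ is pseudo-effective \cite[Theorem 1.1]{Ou}.
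\item If $K_X$ is nef, then it is semi-ample. This is the main theorem of \cite{OA1}, whose hypothesis, logarithmic Iitaka subadditivity, is proved in \cite{OA2}.
\end{enumerate}
\end{theorem}

\medskip\noindent\textbf{Difficulties in higher dimensions.}
Three problems remain after abundance. The first is that a manifold in class $\mathcal C$ need not be K\"ahler. We show that wildness forces it to be, using an eigen-current in the Harvey--Lawson criterion.

The second is to exclude Calabi--Yau manifolds. Theorem~\ref{thm:periodic} handles positive entropy. For zero entropy we prove a lower bound for the volumes of divisors which $\sigma$ distorts boundedly (Proposition~\ref{prop:volume}). The idea of working on a projective bundle over $X\times X$ and comparing two diagonals is taken from the non-vanishing arguments of \cite{OA3,OA1}. Here it is combined with a direct count of initial forms and with the dynamics.

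The third is the uniruled case, where $\sigma$ need not preserve any extremal ray. The volume bound and a boundedness argument give an ample class on the fibres of the maximal rationally connected (MRC) fibration whose orbit spans a semisimple representation. We then show that direct images are flat along suitable curves, and deduce isotriviality in the manner of Cao \cite{Cao}.

\subsection*{Structure of the paper}
Section~\ref{sec:prelim} contains the reduction to the K\"ahler case and sets up an induction on the dimension. Section~\ref{sec:tech} proves the volume bound. In Section~\ref{sec:cy} we prove Theorem~\ref{thm:periodic} and exclude Calabi--Yau manifolds. In Section~\ref{sec:uniruled} we exclude uniruled manifolds and prove Theorem~\ref{thm:main} and Corollary~\ref{cor:torus}.

\section{Preliminaries}\label{sec:prelim}

We refer to \cite{La} for volumes, multiplier ideals and Siu's inequality. We use slopes with respect to movable curve classes, the duality between these classes and pseudo-effective divisors \cite{BDPP}, and the additivity of $\mu_{\max}$ under tensor products (\cite{GKP}, \cite[Section 2]{CP}).

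\subsection{Basic properties of wild automorphisms}
Let $\sigma$ be a wild automorphism of $X$. We recall the following from \cite[Section 2]{JW}.
\begin{enumerate}[label=(W\arabic*)]
\item $X$ is smooth, and all positive powers of $\sigma$ are wild.
\item An equivariant surjective morphism $X\to Y$ is smooth, and $\sigma$ is wild on $Y$. A lift of $\sigma$ to a connected finite \'etale cover is wild.
\item A line bundle $M$ with $\sigma^*M\simeq M$ and $H^0(X,M)\ne0$ is trivial.
\item If $X$ is a torus, then the linear part of $\sigma$ is unipotent and $\sigma$ has zero entropy. If $X$ has a torus as a finite \'etale cover, then $X$ is a torus.
\item If $X$ is K\"ahler and $\kappa(X)\ge0$, then a finite \'etale cover of $X$ is a product of a torus and of projective Calabi--Yau manifolds in the strict sense. Each factor has a wild automorphism.
\item If $X$ is K\"ahler and uniruled, then its MRC fibration can be chosen to be an equivariant smooth morphism.
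\end{enumerate}
Since jumping loci are analytic, equivariant coherent sheaves on $X$ are locally free and equivariant maps between them have constant rank. We put
\[
\Av_m=\frac1{2m+1}\sum_{|j|\le m}(\sigma^j)^*.
\]

\begin{lemma}\label{lem:density}
Let $\sigma$ be a wild automorphism of $X$.
\begin{enumerate}
\item If $Z\subsetneq X$ is analytic, then $\#\{|j|\le m:\sigma^j(x)\in Z\}=o(m)$, uniformly in $x\in X$.
\item If $\omega$ is a K\"ahler class and $\alpha$ is a pseudo-effective $(1,1)$-class, then $\Av_m\alpha+\omega$ is K\"ahler for $m\gg0$. In particular, invariant pseudo-effective classes on a K\"ahler $X$ are nef.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Otherwise a limit of averages along orbit segments is an invariant probability measure that charges $Z$. Take a charged irreducible subvariety $V$ of minimal dimension. Its distinct translates have equal mass and meet in null sets. So $V$ is periodic, which is impossible.

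(2) The Lelong numbers of a closed positive current in $\alpha$ are bounded, and their positive upper level sets are proper analytic subsets. By (1), the Lelong numbers of the averaged currents tend to zero uniformly. The claim follows from Demailly's regularisation theorem \cite{De}.
\end{proof}

\subsection{Wild automorphisms in class $\mathcal C$}

\begin{proposition}\label{prop:kahler}
A compact complex space $X$ in class $\mathcal C$ with a wild automorphism $\sigma$ is a K\"ahler manifold.
\end{proposition}

\begin{proof}
By \cite{DP} there are a Hermitian form $\omega$, a smooth closed real $(1,1)$-form $\theta$, and a current $\theta+dd^c\varphi\ge\omega$ with analytic singularities along some $Z\subsetneq X$. Let $\varphi_j$ be a regularised maximum of $\varphi$ and $-j$. The smooth forms $\theta+dd^c\varphi_j$ are uniformly bounded below, and they dominate $\omega$ outside neighbourhoods shrinking to $Z$. Hence
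\begin{equation}\label{eq:positive}
\langle R,\theta\rangle\ge\langle R,\omega\rangle
\end{equation}
for every positive $dd^c$-closed current $R$ of bidimension $(1,1)$ which has no mass on $Z$.

Suppose that $X$ is not K\"ahler. By \cite{HL} there is a positive current $S$ of bidimension $(1,1)$ and mass one which vanishes on all closed $(1,1)$-forms. Such currents are $dd^c$-closed and form a compact convex set. By the Schauder--Tychonoff theorem we may assume that $\sigma_*S=\lambda S$ with $\lambda>0$.

By \eqref{eq:positive}, $S$ charges $Z$. Choose a charged irreducible subvariety $V\subset Z$ of minimal dimension and put $R=\mathbf 1_VS$. Bassanelli's cut-off theorem \cite{Ba} gives $dd^cR\ge0$. This measure has total mass zero, so $dd^cR=0$. The subvarieties $\sigma^j(V)$ are distinct, and $S$ does not charge their pairwise intersections. Since $\lambda^{-j}\sigma^j_*R=\mathbf 1_{\sigma^j(V)}S$, we get
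\[
\sum_{j\in\ZZ}\lambda^{-j}\langle\sigma^j_*R,\omega\rangle\le1.
\]
So the class $r$ of $R$ in the finite-dimensional dual of $H^{1,1}_{BC}(X)$ satisfies $\lambda^{-j}\sigma_*^jr\to0$ both as $j\to+\infty$ and as $j\to-\infty$. This forces $r=0$. But $\sigma^j(V)\not\subset Z$ for some $j$. Then $\sigma^j_*R$ has no mass on $Z$, and \eqref{eq:positive} shows that its class is non-zero, a contradiction.
\end{proof}

\subsection{Wild automorphisms and fibrations}
Let $T$ be a torus with a wild automorphism $\sigma$. We denote by $T_0$ the identity component of the fixed group of the linear part of $\sigma$. By (W4), $T_0\ne0$ if $T\ne0$. We have
\begin{equation}\label{eq:commute}
\sigma(t+b)=\sigma(t)+b\qquad(t\in T,\ b\in T_0).
\end{equation}
We write $\tau_t$ for translation by $t$.

\begin{lemma}[cf.~{\cite[Lemma 2.11]{OZ}}, \cite{BM}]\label{lem:relative}
Let $\sigma$ be wild on $Y$, and let $p\colon Y\to T$ be an equivariant surjective morphism onto a torus, with connected fibres. Let $E$ be a vector bundle with $\sigma^*E\simeq E\otimes p^*N$ for some line bundle $N$. Then a non-zero section of $E$ over a fibre of $p$ vanishes nowhere.
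\end{lemma}

\begin{proof}
By wildness, $p_*E$ is locally free and commutes with base change, and the image of $p^*p_*E\to E$ is a subbundle. A globally generated bundle with trivial determinant is trivial. So it suffices to treat the determinant of this image. Thus we take a relatively generated line bundle $E=M$, and show by induction on $\dim T$ that it is trivial on the fibres. For $T=0$ this is (W3).

Replace $Y$ by the Stein factorisation of $Y\to\PP(p_*M)$. Then $M$ is $p$-ample, and we must show that the fibres are points. Replacing $M$ by $M^r\otimes p^*(\det p_*M)^{-1}$, where $r$ is the rank of $p_*M$, we may assume that $\sigma^*M\simeq M$.

Put $V_t=(\tau_t^*p_*M)|_{T_0}$. By \eqref{eq:commute}, $V_{\sigma(t)}\simeq V_t$. So the spaces $\Hom(V_0,V_t)$ have constant dimension and form a vector bundle on $T$. The set of $t$ for which this space contains no isomorphism is analytic and invariant, and does not contain $0$. Hence it is empty. In particular $V_0$ is translation invariant, so it has a line subbundle in $\Pic^0(T_0)$ by \cite{Ma,Mo}.

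Extend the inverse of this subbundle to $P\in\Pic^0(T)$. Then $M\otimes p^*P$ has a non-zero section on every fibre of $Y\to T/T_0$, and $\sigma^*P\otimes P^{-1}$ comes from $T/T_0$. By induction, $M\otimes p^*P$ is trivial on those fibres. So $M$ is both ample and trivial on the fibres of $p$, which are therefore points.
\end{proof}

The rest of the proof of Theorem~\ref{thm:main} consists in excluding the following situation.

\begin{setting}\label{set}
Theorem~\ref{thm:main} holds in dimension less than $n$. The compact K\"ahler $n$-fold $X$ has a wild automorphism $\sigma$ and an equivariant surjective morphism $\pi\colon X\to T$ onto a torus, with fibres of dimension $d\ge1$. Moreover, one of the following holds.
\begin{itemize}[leftmargin=4em]
\item[(CY)] $T$ is a point and $X$ is a projective Calabi--Yau manifold in the strict sense.
\item[(RC)] The fibres of $\pi$ are rationally connected.
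\end{itemize}
\end{setting}

In both cases the fibres are simply connected projective manifolds.

\begin{lemma}\label{lem:projective}
In Setting~\ref{set}, the fibres of $\pi$ have no non-zero vector fields, the Kodaira--Spencer map of $\pi$ is everywhere injective, and $X$ and $T$ are projective.
\end{lemma}

\begin{proof}
A vector field on a simply connected projective manifold has a zero, by Borel's fixed point theorem. So the first claim follows from Lemma~\ref{lem:relative} for $E=T_{X/T}$. For the others we may assume (RC).

The linear part of $\Aut_0(X)$ acts trivially on $T$, so it is trivial by the first claim. Thus $\Aut_0(X)$ is a compact torus \cite[Theorem 5.5]{Fu}, acting with finite stabilisers. If it were non-trivial, then $X/\Aut_0(X)$ would be a torus by (W2) and the induction hypothesis. The fibres of $\pi$ would then lie in orbits, which contain no rational curves. Hence $H^0(X,T_X)=0$.

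The Kodaira--Spencer map has constant rank, and its kernel $\pi_*T_X$ is an invariant subbundle of the trivial bundle $T_T$. The dual of this subbundle is globally generated, and has trivial determinant by (W3). So $\pi_*T_X$ is a trivial bundle without sections, that is, zero.

The fibres have $\chi(\OO)=1$. Therefore
\begin{equation}\label{eq:retraction}
z\longmapsto\pi_*\bigl(z\cdot\td_d(T_{X/T})\bigr)
\end{equation}
is a retraction of Hodge structures $H^2(X,\QQ)\to H^2(T,\QQ)$. All holomorphic $2$-forms come from $T$, so its kernel has type $(1,1)$. Projecting a K\"ahler class to the kernel and approximating it by a rational class, we obtain a $\pi$-ample line bundle.

Embed $X$ in a projective bundle over $T$. The bundle of projective frames maps $\mathrm{PGL}$-equivariantly to a Hilbert scheme. By Rosenlicht's theorem, the general orbits in the Zariski closure of the image are separated by finitely many invariant rational functions. These descend to meromorphic functions on $T$, and the fibres of $\pi$ over a general common level set are isomorphic. By the Fischer--Grauert theorem and the injectivity just proved, the general level sets are discrete. So $T$ has algebraic dimension $\dim T$, and both $T$ and $X$ are projective.
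\end{proof}

\subsection{The generic fibre}
We remain in Setting~\ref{set}. In case (RC), the monodromy on $H^2$ of the fibres is finite by the Hodge index theorem. We make it trivial by pulling $X$ back under a multiplication map of $T$, to which $\sigma$ lifts.

Let $k=\CC(T)$, and let $F$ be the geometric generic fibre of $\pi$, a smooth projective variety over $\bar k\simeq\CC$. We lift $\sigma$ to a semilinear automorphism of $F$. The group $\Pic F$ is a lattice in $N^1(F)=\Pic F\otimes\RR$ with trivial Galois action, and the line bundles defined over $k$ have finite index in it. We call an object on $F$ \emph{invariant} if it is defined over $k$ and preserved by a positive power of $\sigma$. The following hold.
\begin{enumerate}[label=(F\arabic*)]
\item $F$ has no non-empty proper invariant closed subset.
\item If $M$ is an invariant line bundle, then non-zero sections of $\Omega^i_F\otimes M$ vanish nowhere, for all $i\ge0$. In particular, an effective divisor with periodic class is zero.
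\item $H^0(F,T_F)=0$. In particular $d\ge2$.
\item The only invariant algebraically integrable foliations on $F$ are $0$ and $T_F$.
\end{enumerate}
The first three follow from wildness and Lemmas~\ref{lem:relative} and~\ref{lem:projective}. For (F4), a non-zero such foliation defines an equivariant rational map from $X$ to its Chow variety, with image of dimension less than $n$. By wildness it is a morphism, and by induction its image is a torus. So it contracts the simply connected fibres of $\pi$.

\section{A technical proposition}\label{sec:tech}

For divisor classes we write $\alpha\le\beta$ if $\beta-\alpha$ is pseudo-effective. Fix an integer $C\ge1$. A big class $\alpha$ is \emph{$C$-tame} for a possibly semilinear automorphism $g$ if $g^*\alpha\le C\alpha$ and $(g^{-1})^*\alpha\le C\alpha$. The constants implicit in $\lesssim$ and $\asymp$ depend only on $(X,\sigma)$ and $C$.

\begin{proposition}\label{prop:volume}
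In Setting~\ref{set}, let $D$ be a non-trivial line bundle on $F$, defined over $k$, with $\sigma^*D\simeq D$. Let $B$ be a big $\QQ$-divisor which is $C$-tame for $\sigma$. Assume that $\pm D\le B$, and that $c_1(\cG)\le B$ for every subsheaf $\cG\subset\Omega^1_F$. Then $\vol(B)\gtrsim1$.
\end{proposition}

We need two lemmas. Let $Y$ be a smooth projective variety of dimension $m$ over $\bar k$, and let $\alpha$ be a big $\QQ$-divisor on it. For $t>0$ and very general $y\in Y$, let $S_y(t)$ be the intersection of the supports of all effective $\Delta\sim_\QQ\alpha$ with $\operatorname{mult}_y\Delta>t$. It is $Y$ if there are none. Let $\cV(t)$ be the set of irreducible subvarieties $V\subset Y\times Y$ that dominate both factors and satisfy $V_y\subset S_y(t)$ for very general $y$. Put
\[
e(t)=\max_{V\in\cV(t)}\dim V-m,\qquad
\varepsilon(\alpha)=\inf\{t:e(t)>0\},\qquad
w(\alpha)=\sup_\Delta\operatorname{mult}_y\Delta .
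\]
For $t<w(\alpha)$ we have $e(t)<m$. For $t<\varepsilon(\alpha)$ the point $y$ is isolated in $S_y(t)$. Bounding a local intersection number at $y$, and counting jets at $y$, gives
\[
\varepsilon(\alpha)\le\vol(\alpha)^{1/m}\le w(\alpha).
\]
We use the differentiation lemma of \cite[Section 2]{EKL} in the following form:
\begin{equation}\label{eq:ekl}
\operatorname{mult}_{V_y}\Delta\ge\operatorname{mult}_y\Delta-t
\qquad\text{for }V\in\cV(t)\text{ and effective }\Delta\sim_\QQ\alpha .
\end{equation}
Indeed, put $\Delta$ in a family parametrised by a generically finite cover of $Y$. As $V$ dominates the second factor, the order of the family along $V$ is computed by derivatives in the parameter. If \eqref{eq:ekl} failed, one such derivative would give a divisor of multiplicity greater than $t$ at $y$ which does not contain $V_y$.

\begin{lemma}[cf.~\cite{HK,AI}]\label{lem:gap}
Suppose that $w(\alpha)>3(4C)^m\varepsilon(\alpha)$. Then there is an algebraically integrable foliation on $Y$, of rank strictly between $0$ and $m$, which is preserved by every $g$ for which $\alpha$ is $C$-tame. Its general leaves are the components of the fibres $V_y$ for some $V\in\cV(w(\alpha)/3)$.
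\end{lemma}

\begin{proof}
The function $e$ is non-decreasing. So there is $t$ with $2t\le w(\alpha)/3$ and $0<e(t/2C)=e(2t)<m$. Call this value $e$, and let $V,V'\in\cV(t)$ have dimension $m+e$.

Take a very general $x$ and a component $G$ of $V_x$. By \eqref{eq:ekl}, a divisor of multiplicity greater than $2t$ at $x$ has multiplicity greater than $t$ at a very general $y\in G$, so it contains $V'_y$. Hence the components of the composite of $V$ and $V'$ obtained in this way belong to $\cV(2t)$. The cycles $V'_y$ for general $y\in G$ thus sweep out a set of dimension $e$, so they are all equal.

In other words, the rational map $y\mapsto[V'_y]$ to the Chow variety contracts $G$. Its image has dimension at least $m-e$, because the $V'_y$ cover a dense subset of $Y$. So the components of the $V_x$ are exactly the general leaves of the foliation defined by this map. In particular, all $V\in\cV(t)$ of dimension $m+e$ give the same foliation.

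If $\alpha$ is $C$-tame for $g$, then $2Cg_*\alpha-\alpha$ is big, so it is $\QQ$-linearly equivalent to a fixed effective divisor. Adding this divisor shows that $g\times g$ maps $\cV(t/2C)$ into $\cV(t)$. Since $e(t/2C)=e$, the foliation is preserved by $g$.
\end{proof}

The lemma applies to Galois conjugations as well as to $\sigma$. So (F4) gives
\begin{equation}\label{eq:width}
\varepsilon(B)\asymp\vol(B)^{1/d}\asymp w(B)\qquad\text{if $B$ is $C$-tame for $\sigma$ on $F$.}
\end{equation}

\begin{lemma}\label{lem:tensor}
Let $L\ge0$ satisfy $c_1(\cG)\le L$ for all subsheaves $\cG\subset\Omega^1_F$, and let $x\in F$ be very general. Let $M$ be a line bundle and $B'$ a big $\QQ$-divisor with $M+jL\le B'$. Then a non-zero section of $(\Omega^1_F)^{\otimes j}\otimes M$ vanishes at $x$ to order at most $2^dw(B')$.
\end{lemma}

\begin{proof}
Let $\mu$ be the blow-up of $x$, with exceptional divisor $E$. We omit $\mu^*$ on divisor classes. Suppose that a section has order $a>2^dw(B')$. Then $B'-2^{-d}aE$ is not pseudo-effective, so it is negative on some movable class $\gamma'$. The class $\gamma=\gamma'+(2^d-1)\mu^*\mu_*\gamma'$ is movable, and
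\[
E\cdot\gamma=E\cdot\gamma',\qquad z\cdot\gamma=2^dz\cdot\gamma'\quad(z\in N^1(F)),\qquad B'\cdot\gamma<aE\cdot\gamma .
\]

We claim that $\mu_{\max,\gamma}(\mu^*\Omega_F^1)\le L\cdot\gamma$. A subsheaf of rank $r$ and determinant $N+bE$ gives a non-zero section $s$ of $\Omega^r_F\otimes N^{-1}$ of order at least $b$ at $x$. In particular $N\le rL$. Let $\cS$ be the saturation of the subsheaf generated by all global sections of this bundle. Its rank is at most $2^d$, so $c_1(\cS)\le2^d(rL-N)$. Since $\Pic F$ is countable, we may assume that $\cS$ is a subbundle at $x$. Wedging $s$ with other sections gives a non-zero section of $\det\cS$ of order at least $b$ at $x$. Hence
\[
bE\cdot\gamma\le c_1(\cS)\cdot\gamma'\le(rL-N)\cdot\gamma,
\]
which proves the claim. The original section now yields $aE\cdot\gamma\le(M+jL)\cdot\gamma\le B'\cdot\gamma$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:volume}]
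Suppose that $\vol(B)$ is small. Replacing $B$ by $qB$ for a suitable large integer $q$, we may assume that
\[
\vol(B)\asymp1,\qquad\pm qD\le B,\qquad c_1(\cG)\le B/q\quad(\cG\subset\Omega^1_F).
\]
We derive a contradiction for $q\gg1$. Let $N$ be large and divisible. By \eqref{eq:width} and Lemma~\ref{lem:tensor}, a non-zero section $s$ of
$((\Omega^1_F)^{\otimes i}\otimes M_1)\boxtimes((\Omega^1_F)^{\otimes j}\otimes M_2)$ with $M_1,M_2\le4NB$ satisfies
\begin{equation}\label{eq:order}
\operatorname{ord}_{(x,x')}s\lesssim N+(i+j)/q .
\end{equation}
This holds whenever $x$ and $x'$ are very general, even if $x=x'$. Indeed, in the K\"unneth formula we can choose for each factor a basis with linearly independent initial forms.

Subscripts will denote pull-backs from the factors of a power of $F$. Consider
\[
Z=\PP\bigl(\OO\oplus\OO(D_1-D_2)\bigr)\to F^2,\qquad
Q=\PP\bigl(\OO\oplus\OO(D_1-D_2-D_3+D_4)\bigr)\to F^4 .
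\]
In each case let $\partial$ be the sum of the two distinguished sections. Put $\alpha=2B_1+2B_2+q\partial$ on $Z$, and $\beta=2(B_1+\dots+B_4)+q\partial$ on $Q$. The weight decomposition for the $\mathbb G_m$-action is
\[
H^0(Z,N\alpha)=\bigoplus_{|a|\le Nq}H^0(F,2NB+aD)\otimes H^0(F,2NB-aD),
\]
and similarly on $Q$. Since $B\le2B+uD\le3B$ for $|u|\le q$, we obtain $\vol(\alpha)\asymp q\asymp\vol(\beta)$.

\smallskip\noindent\emph{Step 1. We have $w(\alpha)\gtrsim q^{1/(d+1)}$.}
The bundle $D_1-D_2-D_3+D_4$ is canonically trivial on $\{x_1=x_3,\ x_2=x_4\}$ and on $\{x_1=x_2,\ x_3=x_4\}$. The unit sections define subvarieties $V_1,V_2\subset Q\setminus\partial$, both isomorphic to $F^2$. They have a common point $y$ over $(x,x,x,x)$, where $x$ is very general. Their tangent spaces at $y$ span a subspace of dimension $3d$ in a space of dimension $4d+1$.

For $0\ne s\in H^0(Q,N\beta)$, let $o(s)$ be its order at $y$ and $o_l(s)$ its order along $V_l$. Let $o$ be the maximum of $o(s)$. The conormal bundle of $V_l$ is an extension of $\OO$ by $\Omega^1_{F^2}$, and $N\beta|_{V_l}=4NB\boxtimes4NB$. The leading term of $s$ along $V_l$ vanishes at $y$ to order at least $o(s)-o_l(s)$. We apply \eqref{eq:order} to its first non-zero graded component for the filtration induced by this extension. This gives
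\[
o(s)-o_l(s)\le b\quad(l=1,2),\qquad\text{where }b\lesssim N+o/q.
\]

Choose linear coordinates on $T_yQ$ in which both $T_yV_l$ are coordinate subspaces. Every monomial in the initial form of $s$ then has degree at most $b$ in each of $3d$ fixed variables. Counting initial forms, we get
\[
qN^{4d+1}\lesssim h^0(Q,N\beta)\le(b+1)^{3d}(o+1)^{d+1}.
\]
Either $o\ge qN$ or $b\lesssim N$. In both cases $o\gtrsim q^{1/(d+1)}N$. For $q\gg1$, a section with $o(s)=o$ has $o_1(s)\ge o-b\ge o/2$.

Restrict this section to the fibre of $Q$ over a very general $(x_3,x_4)$. We get a non-zero section of $N\alpha$ on $Z$, of order at least $o/2$ at a point of $Z\setminus\partial$ over $(x_3,x_4)$. The $\mathbb G_m$-action moves this point to a very general one, and Step 1 follows.

\smallskip\noindent\emph{Step 2. An invariant foliation on $Z$.}
We have $\varepsilon(\alpha)\le\vol(\alpha)^{1/(2d+1)}\lesssim q^{1/(2d+1)}$. So Lemma~\ref{lem:gap} applies for $q\gg1$. It gives a non-zero algebraically integrable foliation on $Z$ which is defined over $k$, and is preserved by $\mathbb G_m$ and by the diagonal action of $\sigma$.

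The $\mathbb G_m$-orbits are not tangent to this foliation. Otherwise, by \eqref{eq:ekl}, a section of some $N\alpha$ would vanish to order at least $Nw(\alpha)/3$ along a very general orbit. Each of its weight components would vanish to that order at a very general point of $F^2$, contrary to \eqref{eq:order} and Step 1.

Let $\cA$ be the bundle on $F^2$ of $\mathbb G_m$-invariant vector fields on $Z\setminus\partial$. It fits into the Atiyah sequence
\[
0\to\OO\to\cA\to p_1^*T_F\oplus p_2^*T_F\to0 .
\]
The foliation descends to a non-zero saturated invariant subsheaf $\cG\subset\cA$ with $\cG\cap\OO=0$.

\smallskip\noindent\emph{Step 3. No such foliation exists.}
Let $E$ be an equivariant bundle on $F$. Then every saturated invariant subsheaf of $p_1^*E$ is pulled back from the first factor. Indeed, if it has rank $r$, the inverse of its determinant is $M_1\boxtimes M_2$ with $M_1,M_2$ periodic in $\Pic F$. Its Pl\"ucker vector lies in $H^0(\bigwedge^rE\otimes M_1)\otimes H^0(M_2)$, and $M_2$ is trivial by (F2). The same holds for $p_2$.

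The kernel $\cA_1$ of $\cA\to p_2^*T_F$ is the pull-back under $p_1$ of the Atiyah bundle of $D$. So $\cG\cap\cA_1=p_1^*\cH$, where $\cH$ is invariant and embeds in $T_F$. The resulting foliation on $F$ is algebraically integrable: its leaves are obtained by intersecting those on $Z$ with the part of $Z$ over $F\times\{x_2\}$, and projecting to $F$. If $\cH\ne0$, then $\cH\to T_F$ is an isomorphism by (F4) and (F1). This splits the Atiyah sequence of $D$, so $c_1(D)=0$, contrary to assumption.

Thus $\cG$ embeds in $p_2^*T_F$, and likewise in $p_1^*T_F$. The saturations of its images are $p_l^*\cH_l$, for invariant subbundles $\cH_l\subset T_F$. So $\cG$ defines an invariant rational isomorphism $p_2^*\cH_2\dashrightarrow p_1^*\cH_1$. Its polar divisor is invariant, hence zero by (F2) and the K\"unneth formula. The map is therefore regular. Its restriction to a general $F\times\{x_2\}$ gives non-zero vector fields on $F$, contradicting (F3).
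\end{proof}

\section{Wild automorphisms of Calabi--Yau manifolds}\label{sec:cy}

Let $\sigma$ be any automorphism of a compact K\"ahler $n$-fold $X$, and put $\mathfrak a=H^{1,1}(X,\RR)$. We use polarised Hodge--Lefschetz modules as in \cite{Cat}, indexed so that $\mathfrak a$ acts with bidegree $(1,1)$. By a \emph{$\sigma$-module} we mean such a module $(M,Q)$, polarised by every K\"ahler class, together with a real bigraded automorphism $g$ and a constant $c>0$ satisfying
\[
g(av)=\sigma^*(a)g(v),\qquad Q(gu,gv)=c\,Q(u,v)\qquad(a\in\mathfrak a,\ u,v\in M).
\]
For example, $H^*(X,\RR)$ is a $\sigma$-module with $c=1$. Let $A_i(M)$ be the image of $\Sym^i\mathfrak a$ in $\End(M)$, with its induced action of $\sigma^*$.

\begin{lemma}\label{lem:weights}
Let $M$ be a $\sigma$-module and $\beta$ an eigenvalue of $g$ on $M^{p,q}$. Then there are $i,j\ge0$, and eigenvalues $x$ and $y$ of $\sigma^*$ on $A_i(M)$ and $A_j(M)$ respectively, such that
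\[
M^{p-i,q-i}\ne0\qquad\text{and}\qquad|\beta|^2=c\,|x|/|y|.
\]
\end{lemma}

\begin{proof}
We use induction on $\dim M$. If $A_1(M)=0$, then $M$ is concentrated in the middle degree, and $Q$ gives a definite Hermitian form on $M^{p,q}$. So $|\beta|^2=c$, and we take $i=j=0$.

Otherwise, let $\mathcal K$ be the closure of the image of the K\"ahler cone in $A_1(M)$. For $L\in\mathcal K$ consider
\[
M'=M/\ker L\ \text{ with the form }Q(u,Lv),\qquad
M''=\ker L/(\ker L\cap LM)\ \text{ with the form }Q.
\]
Both are Hodge--Lefschetz modules polarised by every K\"ahler class $\omega$. For $M'$ this is the descent lemma of Cattani--Kaplan--Schmid \cite[Theorem 3.2]{Cat}. The module $M''$ is the primitive part of the middle graded piece of the monodromy filtration of $L$. By \cite[Theorem 6.16]{Sc}, the nilpotent orbit of $(L,\omega)$ induces a nilpotent orbit of $\omega$ on $M''$. By \cite[Theorem 3.3]{CK}, the monodromy filtration of $\omega$ on $M''$ is the one given by the grading. So $\omega$ polarises $M''$, by \cite[Theorem 6.16]{Sc} again.

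If $\pm L\in\mathcal K$, then $M'$ is polarised by two opposite forms, so $L=0$. Thus $\mathcal K$ contains no line. By the Perron--Frobenius theorem there is $0\ne L\in\mathcal K$ with $\sigma^*L=\lambda L$ and $\lambda>0$. For this $L$, the modules $M'$ and $M''$ are $\sigma$-modules of smaller dimension, with constants $c/\lambda$ and $c$. The spaces $A_i(M')$ and $A_i(M'')$ are quotients of $A_i(M)$. Multiplication by $L$ embeds $A_i(M')$ in $A_{i+1}(M)$ and multiplies eigenvalues by $\lambda$.

The eigenvalue $\beta$ occurs in bidegree $(p,q)$ on $M''$, on $M'$, or on $LM$. In the first case we are done by induction. In the second, induction gives $|\beta|^2=c|x|/|\lambda y|$, and we increase $j$ by one. In the third, $\beta/\lambda$ occurs on $(M')^{p-1,q-1}$. Induction then gives $|\beta|^2=c|\lambda x|/|y|$, and we increase $i$ by one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:periodic}]
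Let $\sigma$ have positive entropy and no periodic point. Let $d_i$ be the spectral radius of $\sigma^*$ on $H^{i,i}(X)$, and let $a$ be the least index at which $d_i$ is maximal. By the Gromov--Yomdin theorem $d_a>1$, so $a\ge1$. Choose an eigenvalue $\beta$ on $H^{a,a}(X)$ with $|\beta|=d_a$. The Atiyah--Bott formula \cite{AB} for $\Omega^a_X$ gives
\[
\sum_q(-1)^q\operatorname{tr}\bigl((\sigma^m)^*\mid H^{a,q}(X)\bigr)=0\qquad(m\ge1).
\]
So $\beta$ also occurs on some $H^{a,q}(X)$ with $q-a$ odd.

Apply Lemma~\ref{lem:weights} to this occurrence, so that $d_a^2=|x|/|y|$. We have $|x|\le d_i\le d_a$, and by Poincar\'e duality $|y|^{-1}\le d_{n-j}\le d_a$. Hence $d_i=d_a$, and so $i\ge a$. Since $H^{a-i,q-i}(X)\ne0$, we must have $i=a$ and $H^{0,q-a}(X)\ne0$. But $q-a$ is odd and less than $n$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:cy}
Case (CY) of Setting~\ref{set} does not occur.
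\end{proposition}

\begin{proof}
Here $F=X$. By Theorem~\ref{thm:periodic}, $\sigma$ has zero entropy. By Kronecker's theorem, after taking a power we may assume that $\sigma^*$ is unipotent on $\Pic X$. Let $A$ be an ample divisor, and put $D=(\sigma^*-1)^jA$, where $j\ge0$ is maximal with $D\ne0$. Then $D$ is invariant. It is nef, being a positive multiple of $\lim m^{-j}(\sigma^m)^*A$. It is not big, by (W3).

For rational $\eta>0$ the divisors $B=D+\eta A$ are $C$-tame, with $C$ independent of $\eta$. They satisfy $\pm D\le B$. By \cite[Theorem 1.3]{CP}, every $\cG\subset\Omega^1_X$ has $c_1(\cG)\le K_X=0\le B$. But $\vol(B)\to0$ as $\eta\to0$, contradicting Proposition~\ref{prop:volume}.
\end{proof}

\section{Wild automorphisms of uniruled manifolds}\label{sec:uniruled}

We now consider case (RC) of Setting~\ref{set}. Put $K=K_F$ and $\rho=\dim N^1(F)$. Let $p$ be the characteristic polynomial of $\sigma^*$ on $N^1(F)$, and let $\nu$ be the value at $\sigma^*$ of the square-free part of $p$. Then $\nu$ is an integral nilpotent operator, and $\sigma^*$ is semisimple on $\ker\nu$.

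\begin{proposition}\label{prop:semisimple}
There is an ample divisor on $X$ whose restriction to $F$ lies in $\ker\nu$.
\end{proposition}

\begin{proof}
We construct classes depending on a parameter $t\to\infty$. All implicit constants are independent of $t$. In this proof, effective divisors on $F$ are defined over $k$, and \emph{prime} means irreducible over $k$.

\smallskip\noindent\emph{Step 1. Classes almost killed by $\nu$.}
Fix an ample class $A_0$ which is $C_0$-tame. The ample classes $A_t=\exp(t\sigma^*)A_0$ are also $C_0$-tame. We claim that $\pm\nu A_t\le o(1)A_t$.

Let $\gamma$ be any movable class with $A_t\cdot\gamma=1$. The functionals $\ell(h)=hA_t\cdot\gamma$ on the finite-dimensional algebra $\CC[\sigma^*]$ are uniformly bounded, by tameness. The entire function $b(z)=\exp(z\sigma^*)A_0\cdot\gamma$ has non-negative Taylor coefficients, and $b'\le C_0b$ on the positive real axis. So for real $s$,
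\[
|\ell(e^{is\sigma^*})|=|b(t+is)|\le b(|t+is|)\le e^{C_0s^2/2t}.
\]
If $\ell_\infty$ is a limit of such functionals as $t\to\infty$, then the exponential polynomial $\ell_\infty(e^{is\sigma^*})$ is bounded on $\RR$. It therefore has no term involving a positive power of $s$. Thus $\ell_\infty$ vanishes on the nilradical of $\CC[\sigma^*]$, and in particular on $\nu$. This proves the claim.

Since $K$ is not pseudo-effective, there is a positive multiple $A$ of $A_t$ such that $K+A$ is pseudo-effective but not big. Put
\[
B=K+2A,\qquad\|z\|=\inf\{c\ge0:\pm z\le cB\}.
\]
We call a class $z$ \emph{bounded} if $\|z\|\lesssim1$. We have $A\le B$ and $\pm K\le B$, and $B$ is $2C_0$-tame. So $\sigma^*$ has bounded operator norm. Since $\nu K=0$, we also have $\|\nu B\|\to0$.

We apply Section~\ref{sec:tech} to a $\QQ$-divisor between $B$ and $2B$; the symbols $\varepsilon(B)$ and $w(B)$ refer to that divisor. We claim that
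\begin{equation}\label{eq:one}
\varepsilon(B)\asymp w(B)\asymp\vol(B)\asymp1 .
\end{equation}
Apply \cite[Theorem 1.3]{CP} to a smooth pair $(F,\Delta)$ with $A\le\Delta\le2A$. It shows that $c_1(\cG)\le K+\Delta\le B$ for all $\cG\subset\Omega^1_F$. Hence $\vol(B)\gtrsim1$, by Proposition~\ref{prop:volume} with $D=K$.

Next take a klt pair $(F,\Delta)$ with $\Delta\ge A/2$ and $K+\Delta$ not pseudo-effective. By \cite[Corollary 1.3.3]{BCHM} there is a birational contraction $F\dashrightarrow F'$ onto a $(K+\Delta)$-Mori fibre space. By the Miyaoka--Mori theorem, its general fibres are covered by curves $\Gamma$ with $\Delta'\cdot\Gamma<-K_{F'}\cdot\Gamma\le2d$, where $\Delta'$ is the transform of $\Delta$. The transform of $B$ has degree at most $8d$ on these curves. So $\varepsilon(B)\lesssim1$, and \eqref{eq:width} gives \eqref{eq:one}.

\smallskip\noindent\emph{Step 2. Norms and degrees.}
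Call a divisor class \emph{mobile} if it is a limit of push-forwards of nef classes from smooth birational models over $F$. For nef $M'$ and nef and big $H$, Siu's inequality says that $M'\le d\,(M'\cdot H^{d-1}/H^d)H$. We apply it to Fujita approximations $H$ of $B$ and use \eqref{eq:one}. This gives
\begin{equation}\label{eq:siu}
\|M\|\lesssim\min\{M\cdot\langle B^{d-1}\rangle,\ \vol(B+M)\}\qquad\text{for mobile }M.
\end{equation}
Here the positive product $\langle B^{d-1}\rangle$ is a movable class with $B\cdot\langle B^{d-1}\rangle=\vol(B)$; see \cite{BDPP,BFJ}. Put $\gamma_1=\sum_{j=0}^\rho\sigma^j_*\langle B^{d-1}\rangle$, so that $B\cdot\gamma_1\lesssim1$.

Let $E$ be a prime divisor. Its translates are distinct by (F1). So $p(\sigma^*)E$ is the divisor of a non-constant rational function $\varphi_E$, and $E$ occurs in it with coefficient $p(0)=\pm1$. The polar divisor $M_E$ of $\varphi_E$ is mobile, and
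\[
E\le M_E\lesssim\sum_{j=0}^\rho(\sigma^j)^*E .
\]
Since $M_E$ moves in a pencil and $w(B)\lesssim1$, we have $\|M_E\|\gtrsim1$. Applying \eqref{eq:siu} to $M_E$, and then taking sums and limits, we obtain
\begin{equation}\label{eq:degree}
E\cdot\gamma_1\gtrsim1\quad\text{for prime }E,\qquad\qquad\|z\|\lesssim z\cdot\gamma_1\quad\text{for }z\ge0 .
\end{equation}

\smallskip\noindent\emph{Step 3. There is a bounded non-zero effective integral divisor.}
Choose a movable class $\gamma_0$ with $(K+A)\cdot\gamma_0=0$ and $A\cdot\gamma_0=1$. Put $\gamma=\gamma_0+\delta\gamma_1$, where $\delta>0$ is small and independent of $t$. It is fixed in the second case below; bounds obtained after that choice may depend on it. We have
\[
-K\cdot\gamma\ge1/2,\qquad B\cdot\gamma\le2,\qquad(K+A)\cdot\gamma\lesssim\delta .
\]

Suppose first that $T_F$ is not $\gamma$-semistable. Its maximal destabilising subsheaf $\cF$ is defined over $k$, and has rank $r<d$ and positive slope. For slope reasons it is closed under the Lie bracket. By \cite[Theorem 1.1]{CP} it is algebraically integrable, with rationally connected leaves.

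As $T_F\simeq\Omega_F^{d-1}\otimes K^{-1}$, a subsheaf of $T_F^{\otimes j}$ of rank $l$ has $c_1\le djlB$. So $M_0=\det\cF$ satisfies $drB-M_0\ge0$ and $(drB-M_0)\cdot\gamma\le2dr$. By \eqref{eq:degree}, $M_0$ is bounded.

Consider the subsheaves $M_j=(\sigma^j)^*M_0\subset\bigwedge^rT_F$. Let $l$ be maximal such that $M_0,\dots,M_{l-1}$ are generically independent, and let $\cS$ be the saturation of their sum. Then $\cS$ contains $M_l$, so $\sigma^*\cS=\cS$. The wedge product defines an effective divisor in the class $\det\cS-\sum_{j<l}M_j$, and this class is bounded.

It remains to see that this divisor is non-zero. Otherwise $\sum_{j<l}M_j$ is fixed by $\sigma^*$, so $M_l\simeq M_0$. Then the determinant $N=K+M_0$ of the conormal sheaf of $\cF$ is an invariant line bundle. By (F2), non-zero sections of $\Omega_F^{d-r}\otimes N^{-1}$ vanish nowhere. Thus $\cF$ is regular, and a general leaf $G$ is a rationally connected projective manifold with trivial normal bundle. Sections of $\Omega_F^{d-r}\otimes N^{-1}$ restrict injectively to $G$, and $h^0(G,\Omega^{d-r}_F|_G)=1$. So the twisted form defining $\cF$ is unique up to a scalar. Hence $\cF$ is invariant, contradicting (F4).

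Suppose now that $T_F$ is $\gamma$-semistable. We first show that
\begin{equation}\label{eq:wronskian}
\vol(z)^{1/d}\lesssim z\cdot\gamma\qquad\text{for every big class }z .
\end{equation}
We may assume $z$ rational. Filter the trivial bundle $H^0(F,mz)\otimes\OO_F$ by the order of vanishing at the variable point. The $j$-th graded piece embeds in $\Sym^j\Omega^1_F\otimes\OO(mz)$. So its rank $r_j$ is at most $\binom{j+d-1}{d-1}$, and its slope is at most $mz\cdot\gamma-j/2d$. The degrees add up to zero, so the mean of $j$ with weights $r_j$ is at most $2dm\,z\cdot\gamma$. By the bound on $r_j$, this mean is $\gtrsim h^0(mz)^{1/d}$ for large divisible $m$. This proves \eqref{eq:wronskian}.

Put $B_\delta=K+(1+\delta)A$, so that $\delta B\le B_\delta\le B$. Let $B_\delta=P+N$ be its divisorial Zariski decomposition \cite{Na}. Then $P$ is mobile and $P\cdot\gamma\lesssim\delta$. By \eqref{eq:wronskian}, $\vol(B+P/\delta)\lesssim1$. So \eqref{eq:siu} gives $\|P\|\lesssim\delta$, with a constant independent of $\delta$. We fix $\delta$ so small that
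\[
-(1-\delta)K+2N=(1+\delta)B-2P\ge B/2 .
\]
The integral divisor $G_m=-mK+\lceil2mN/(1-\delta)\rceil$ then satisfies $G_m\ge mB/2$.

Since $\varepsilon(B)\gtrsim1$, divisors in a bounded multiple of $B$ give a multiplier ideal which has a very general point $x$ as an isolated zero and lies in $\mathfrak m_x^2$. By Nadel vanishing, $K+G_m$ separates $1$-jets at $x$ for some $m\lesssim1$. So the moving part $M$ of $|K+G_m|$ is non-zero. We have $B+M\le(m/\delta)B_\delta+N'$, with $N'$ effective and supported on $N$. Adding $N'$ does not change the volume, by \cite[Theorem B]{FKL}. Hence $\vol(B+M)\lesssim1$, and $M$ is bounded by \eqref{eq:siu}. This completes Step 3.

\smallskip\noindent\emph{Step 4. A bounded birational model.}
Take a bounded prime divisor $E$. The functions $(\sigma^j)^*\varphi_E$ for $0\le j<d$ are algebraically independent over $k$. Otherwise the longest independent initial segment would define an invariant foliation, contradicting (F4). So the sum $H$ of their polar divisors is bounded and defines a generically finite map. It is standard that $|K+(d+2)H|$ then defines a birational map. Let $|M|$ be its moving part, which is bounded.

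Every prime divisor contracted by $|M|$ lies in the ramification divisor of the map to $\PP^d$ given by $d+1$ general sections. That divisor has class $K+(d+1)M$. By \eqref{eq:degree}, the number $J$ of contracted prime divisors is $\lesssim1$. Replace $M$ by $\sum_{j=0}^J(\sigma^j)^*M$. A prime divisor contracted by the new system would have $J+1$ distinct translates contracted by the old one. So now $|M|$ contracts no divisor, and $M$ is still bounded.

The image of $F$ under $|M|$ has degree at most $\vol(M)\lesssim1$. So it has a resolution $Y$ in one of finitely many smooth projective families, independent of $t$. The birational map $h\colon Y\dashrightarrow F$ satisfies $h_*h^*=\mathrm{id}$ on $N^1(F)$. Since $Y$ is rationally connected, $H^1(\OO_Y)=H^2(\OO_Y)=0$. So the Picard group is \'etale locally constant in these families. Hence $N^1(Y)$ is spanned by boundedly many very ample divisors $L_i\lesssim\OO_Y(1)$, whose intersection numbers with each other and with $K_Y$ are $\lesssim1$ in absolute value.

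The integral classes $e_i=h_*L_i$ are bounded and span $N^1(F)$. Let $\Gamma_i$ be the image in $F$ of a general complete intersection curve of class $L_i\cdot L_1^{d-2}$. Such a curve avoids the indeterminacy locus of $h$, so $z\cdot\Gamma_i=h^*z\cdot L_i\cdot L_1^{d-2}$. By the Hodge index theorem, the movable curves $\Gamma_i$ span the dual of $N^1(F)$. Since $F$ is smooth and $A$ is nef,
\[
K\cdot\Gamma_i\le K_Y\cdot L_i\cdot L_1^{d-2}\lesssim1,\qquad
A\cdot\Gamma_i\le\vol(A+e_i+e_1)\lesssim1 .
\]
Thus $B\cdot\Gamma_i\lesssim1$, and so $|z\cdot\Gamma_i|\lesssim\|z\|$ for all $z$.

\smallskip\noindent\emph{Step 5. Conclusion.}
Extract bases from the $e_i$ and from the $\Gamma_j$. The integer matrices $(e_i\cdot\Gamma_j)$ and $(\nu e_i\cdot\Gamma_j)$ have bounded entries, and the first is invertible. So in the basis $(e_i)$, the norm $\|\cdot\|$ is uniformly equivalent to the coordinate norm, and there are only finitely many possibilities for the matrix of $\nu$. It follows that
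\[
\operatorname{dist}(B,\ker\nu)\lesssim\|\nu B\|\longrightarrow0 .
\]
Every class at distance less than $1$ from $B$ is big. Hence $\ker\nu$ contains a big class.

Write this class as $(\omega+E)|_F$, with $\omega$ an ample class and $E$ an effective $\RR$-divisor on $X$. There is $c>0$ such that $\Av_m\omega-c\omega$ is nef for all $m$. Indeed, degree against $\omega$ is comparable to a norm on the cone of curves. In a Jordan basis, each coordinate of $\sigma_*^j\Gamma$ has the form $\lambda^jf(j)$, with $f$ a polynomial of bounded degree. We have $|\lambda^j|\ge1$ on one half of $[-m,m]$, and the mean of $|f(j)|$ on that half is $\gtrsim|f(0)|$.

By Lemma~\ref{lem:density}~(2), $\Av_m(\omega+E)$ is therefore ample for $m\gg0$. Its restriction to $F$ lies in $\ker\nu$. As this is a rational linear condition, the proposition follows.
\end{proof}

\begin{proposition}\label{prop:rc}
Case (RC) of Setting~\ref{set} does not occur.
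\end{proposition}

\begin{proof}
We have $T\ne0$, since an automorphism of a rationally connected manifold has a fixed point. Read in Chow groups, \eqref{eq:retraction} is an equivariant retraction $\Pic(X)_\QQ\to\Pic(T)_\QQ$. Its kernel is equivariantly isomorphic to $\Pic(F)_\QQ$. By Proposition~\ref{prop:semisimple}, there is thus a finite-dimensional invariant subspace $\Lambda\subset\Pic(X)_\QQ$ on which $\sigma^*$ is semisimple and which contains a $\pi$-ample line bundle $L$. Replacing $L$ by a multiple, we assume that $R^i\pi_*L^m=0$ for all $i,m\ge1$.

For $L_1,\dots,L_j\in\Lambda$, the classes $\pi_*(L_1\cdots L_j\cdot\td_{d+1-j}(T_{X/T}))$ span a semisimple subrepresentation of $\Pic(T)_\QQ$. But $\sigma^*$ is unipotent on $\Pic(T)_\QQ$ by (W4). So all these classes are fixed.

A fixed line bundle $M$ on $T$ is numerically trivial on the cosets of $T_0$. Indeed, by \eqref{eq:commute} the morphism $t\mapsto(\tau_t^*M)|_{T_0}\in\Pic(T_0)$ is constant on orbits, hence constant. So $M|_{T_0}$ is translation invariant.

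Fix a non-constant map $\iota\colon\Sigma\to T_0$ from a smooth projective curve, and a point $c_0\in\Sigma$. Let $Y_t$ be the fibre over $t$ of
\[
X\times\Sigma\longrightarrow T,\qquad(x,c)\longmapsto\pi(x)-\iota(c).
\]
Then $Y_t\to\Sigma$ is the pull-back of $\pi$ under $\tau_t\circ\iota$. Let $\Phi$ be its fibre over $c_0$, and put $V_{m,t}=(\tau_t\circ\iota)^*\pi_*L^m$. The previous two paragraphs and the Grothendieck--Riemann--Roch theorem give
\begin{equation}\label{eq:zero}
L_0\cdots L_d\cdot Y_t=0\quad(L_0,\dots,L_d\in\Lambda),\qquad\deg V_{m,t}=0 .
\end{equation}

We claim that for very general $t$ we have $H^0(Y_t,mL-\Phi)=0$ for all $m\ge1$. Otherwise, for some $m$, there is an effective divisor $E$ on $X\times\Sigma$ whose class on each $Y_t$ is $mL-\Phi$. Remove from $E$ all components of the form $X\times\{c\}$. Its numerical class on $Y_t$ becomes $mL-b\Phi$ with $b\ge1$.

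By \eqref{eq:commute}, the automorphism $\sigma\times\mathrm{id}$ permutes the $Y_t$. By Lemma~\ref{lem:density}~(1), any finite subset of $X\times\Sigma$ is avoided by some $(\sigma^j\times\mathrm{id})^*E$. So we can choose $j_0,\dots,j_d$ successively such that the corresponding divisors meet properly on $Y_t$. Put $L_i=m(\sigma^{j_i})^*L$. These classes are $\pi$-ample, so \eqref{eq:zero} gives
\[
0\le\prod_{i=0}^d(L_i-b\Phi)\cdot Y_t=-b\sum_{i=0}^d\Bigl(\prod_{l\ne i}L_l\Bigr)\cdot\Phi<0 .
\]
This contradiction proves the claim.

Fix a very general $t$. Then every $V_{m,t}$ is semistable. Otherwise, having degree zero, it would contain an ample subbundle $V'$. For $l\gg0$ the bundle $\Sym^lV'\otimes\OO(-c_0)$ is globally generated, which gives a non-zero section of $lmL-\Phi$.

Semistable bundles of degree zero on $\Sigma$ form a neutral Tannakian category over $\CC$ \cite{Si}. Its fibre functors at any two points are therefore isomorphic as tensor functors. Hence the fibres of the graded algebra $\bigoplus_mV_{m,t}$ are all isomorphic, and so are the fibres of $Y_t\to\Sigma$. By the Fischer--Grauert theorem, the Kodaira--Spencer map of $\pi$ vanishes on the tangent vectors of $t+\iota(\Sigma)$. This contradicts Lemma~\ref{lem:projective}.
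\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use induction on $n=\dim X$, the case $n=0$ being trivial. By Proposition~\ref{prop:kahler}, $X$ is a K\"ahler manifold.

If $X$ were uniruled, the base of its MRC fibration would be a torus, by (W6), (W2) and induction. Proposition~\ref{prop:rc} excludes this. So $K_X$ is pseudo-effective by Theorem~\ref{thm:input}~(1), and nef by Lemma~\ref{lem:density}~(2). Theorem~\ref{thm:input}~(2) gives $\kappa(X)\ge0$.

The cover in (W5) has no Calabi--Yau factor of dimension less than $n$, by induction. It has none of dimension $n$, by Proposition~\ref{prop:cy}. So the cover is a torus. By (W4), $X$ is a torus and $\sigma$ has zero entropy.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:torus}]
Take an irreducible periodic subvariety of minimal dimension. It lies in class $\mathcal C$, and a power of the automorphism is wild on it. By Theorem~\ref{thm:main} it is a complex torus.
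\end{proof}

\begin{thebibliography}{BCHM}
\bibitem[AI]{AI} F. Ambro and A. Ito, \emph{Successive minima of line bundles}, Adv. Math. 365 (2020).
\bibitem[AB]{AB} M. F. Atiyah and R. Bott, \emph{A Lefschetz fixed point formula for elliptic complexes II}, Ann. of Math. 88 (1968).
\bibitem[Ba]{Ba} G. Bassanelli, \emph{A cut-off theorem for plurisubharmonic currents}, Forum Math. 6 (1994).
\bibitem[BM]{BM} J. Bell and R. Moosa, \emph{Wild automorphisms and compound isotriviality}, preprint.
\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).
\bibitem[BDPP]{BDPP} S. Boucksom, J.-P. Demailly, M. P\u aun and T. Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. 22 (2013).
\bibitem[BFJ]{BFJ} S. Boucksom, C. Favre and M. Jonsson, \emph{Differentiability of volumes of divisors and a problem of Teissier}, J. Algebraic Geom. 18 (2009).
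\bibitem[CP]{CP} F. Campana and M. P\u aun, \emph{Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. IH\'ES 129 (2019).
\bibitem[Cao]{Cao} J. Cao, \emph{Albanese maps of projective manifolds with nef anticanonical bundles}, Ann. Sci. \'Ec. Norm. Sup\'er. 52 (2019).
\bibitem[Cat]{Cat} E. Cattani, \emph{Mixed Lefschetz theorems and Hodge--Riemann bilinear relations}, Int. Math. Res. Not. (2008); arXiv:0707.1352.
\bibitem[CK]{CK} E. Cattani and A. Kaplan, \emph{Polarized mixed Hodge structures and the local monodromy of a variation of Hodge structure}, Invent. Math. 67 (1982).
\bibitem[De]{De} J.-P. Demailly, \emph{Regularization of closed positive currents and intersection theory}, J. Algebraic Geom. 1 (1992).
\bibitem[DP]{DP} J.-P. Demailly and M. P\u aun, \emph{Numerical characterization of the K\"ahler cone of a compact K\"ahler manifold}, Ann. of Math. 159 (2004).
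\bibitem[EKL]{EKL} L. Ein, O. K\"uchle and R. Lazarsfeld, \emph{Local positivity of ample line bundles}, J. Differential Geom. 42 (1995).
\bibitem[Fu]{Fu} A. Fujiki, \emph{On automorphism groups of compact K\"ahler manifolds}, Invent. Math. 44 (1978).
\bibitem[FKL]{FKL} M. Fulger, J. Koll\'ar and B. Lehmann, \emph{Volume and Hilbert function of $\RR$-divisors}, Michigan Math. J. 65 (2016).
\bibitem[GKP]{GKP} D. Greb, S. Kebekus and T. Peternell, \emph{Movable curves and semistable sheaves}, Int. Math. Res. Not. (2016).
\bibitem[HL]{HL} R. Harvey and H. B. Lawson, \emph{An intrinsic characterization of K\"ahler manifolds}, Invent. Math. 74 (1983).
\bibitem[HK]{HK} J.-M. Hwang and J. Keum, \emph{Seshadri-exceptional foliations}, Math. Ann. 325 (2003).
\bibitem[JW]{JW} J. Jia and L. Wang, \emph{Wild automorphisms of compact complex spaces of lower dimensions}, arXiv:2211.12245.
\bibitem[Ki]{Ki} A. Kirson, \emph{Wild automorphisms of varieties with Kodaira dimension $0$}, Ann. Univ. Ferrara 56 (2010).
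\bibitem[La]{La} R. Lazarsfeld, \emph{Positivity in algebraic geometry I, II}, Springer, 2004.
\bibitem[Ma]{Ma} Y. Matsushima, \emph{Fibr\'es holomorphes sur un tore complexe}, Nagoya Math. J. 14 (1959).
\bibitem[Mo]{Mo} A. Morimoto, \emph{Sur la classification des espaces fibr\'es vectoriels holomorphes sur un tore complexe admettant des connexions holomorphes}, Nagoya Math. J. 15 (1959).
\bibitem[Na]{Na} N. Nakayama, \emph{Zariski-decomposition and abundance}, MSJ Memoirs 14, 2004.
\bibitem[OZ]{OZ} K. Oguiso and D.-Q. Zhang, \emph{Wild automorphisms of projective varieties, the maps which have no invariant proper subsets}, arXiv:2002.04437.
\bibitem[OA1]{OA1} OpenAI, \emph{Log abundance for compact K\"ahler spaces under logarithmic Iitaka subadditivity}, preprint, October 2026, github.com/openai/math.
\bibitem[OA2]{OA2} OpenAI, \emph{Orbifold and logarithmic Iitaka subadditivity}, preprint, September 2026, github.com/openai/math.
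\bibitem[OA3]{OA3} OpenAI, \emph{Log abundance in characteristic zero}, preprint, September 2026, github.com/openai/math.
\bibitem[Ou]{Ou} W. Ou, \emph{A characterization of uniruled compact K\"ahler manifolds}, arXiv:2501.18088.
\bibitem[RRZ]{RRZ} Z. Reichstein, D. Rogalski and J. J. Zhang, \emph{Projectively simple rings}, Adv. Math. 203 (2006).
\bibitem[Sc]{Sc} W. Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. 22 (1973).
\bibitem[Si]{Si} C. Simpson, \emph{Higgs bundles and local systems}, Publ. Math. IH\'ES 75 (1992).
\end{thebibliography}

\end{document}
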